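\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\num}{\mathcal N}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\U}{\mathcal U}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title{Simple curves in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a closed negatively curved manifold, we count the closed geodesics that
can be drawn as simple curves on a $\pi_1$-injective closed orientable
surface of genus $g$. If there are any, then the number of length at most
$L$ is asymptotic to $cL^{6g-6}$, however distorted the surfaces may be.
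The same holds in every torsion-free hyperbolic group. We also show that
automorphism orbits of conjugacy classes in such a group grow either
exponentially or at most polynomially, and we find the asymptotics in the
second case when the surfaces of the JSJ decomposition are orientable.
\end{abstract}

\maketitle

Let $G$ be a torsion-free hyperbolic group acting geometrically (that is,
properly, cocompactly and by isometries) on a proper geodesic space $X$,
and let $\ell$ denote stable translation length. If $G$ is the fundamental
group of a closed negatively curved manifold, then conjugacy classes are
closed geodesics and $\ell$ is their length. Let $S$ be the closed
orientable surface of genus $g\ge2$. Call a conjugacy class of $G$
\emph{simple of genus $g$} if it is the image of an essential simple closed
curve under some injection $\pi_1(S)\to G$. Let $\num_g(L)$ be the number
of such classes, up to inversion, with $\ell\le L$.

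\begin{thmA}
If $G$ contains a copy of $\pi_1(S)$, then there is $c>0$ such that
\begin{equation}\label{main}
\num_g(L)\sim c\,L^{6g-6}.
\end{equation}
More precisely, fix one copy $H$ of $\pi_1(S)$ and one topological type
$\gamma$ of simple curve. The number of classes with $\ell\le L$ that
contain a curve of type $\gamma$ in $H$ is asymptotic to
$\mathfrak c(\gamma)B(H,X)L^{6g-6}$. Here $\mathfrak c(\gamma)$ is
Mirzakhani's frequency, and $0<B(H,X)<\infty$ does not depend on $\gamma$.
\end{thmA}

On a surface, the curves of one type form an orbit of the mapping class
group. This suggests a second counting problem. For a nontrivial conjugacy
class $\gamma$ of $G$, let $\num(L,\gamma)$ be the number of classes in
$\Out(G)\gamma$ with $\ell\le L$.

\begin{thmB}
Suppose that $G$ is neither cyclic nor free of rank two. If $\gamma$ does
not lie in a one-ended free factor of $G$, then $\num(L,\gamma)$ grows
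exponentially. If it does, then $\num(L,\gamma)$ is bounded by a
polynomial. If in addition the hanging surfaces of that factor are
orientable, then
\begin{equation}\label{orbit}
\num(L,\gamma)\sim c\,L^{d},
\end{equation}
where $c>0$ and $d$ is the integer given by \eqref{exponent} below.
\end{thmB}

We recall what is known when $G$ is itself a surface group. Birman and
Series \cite{bs} proved that the number of simple geodesics grows at most
polynomially. McShane and Rivin \cite{mr} found its asymptotics on the
punctured torus. Rivin \cite{rivin} found the order of growth on every
orientable surface, and asked about an asymptotic formula and about curves
with self-intersections. Mirzakhani answered both questions
\cite{mir1,mir2}; see also Erlandsson and Souto \cite{es}. For simple
curves, Eskin, Mirzakhani and Mohammadi \cite{emm} obtained a power saving.
The result closest to ours is that of Erlandsson, Parlier and Souto
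\cite{eps}, who replaced hyperbolic length by translation length in any
geometric action of the surface group. In particular, they count the curves
on a \emph{quasiconvex} surface subgroup of $G$.

In all of this work the length is comparable to hyperbolic length on the
surface. For a general surface subgroup it is not. If $H$ is the fibre of a
hyperbolic $3$-manifold fibring over the circle, then infinitely many
simple curves have the same length, and the length vanishes on two measured
laminations. That example could be treated using Brock's continuity theorem
\cite{brock}. But distorted subgroups of hyperbolic groups come in great
variety \cite{mitra}, and there is no classification of surface subgroups
to appeal to.

The main new step is Lemma \ref{straight}. It says that, up to the action
of the normaliser of $H$, \emph{every} simple geodesic on $S$ is a uniform
quasigeodesic in $X$. It plays the part that Thurston's pleated surfaces
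play in dimension three. The proof uses the canonical representatives of
Rips and Sela \cite{rs2}. The idea of drawing a pattern of bounded
complexity on a triangulation comes from Delzant \cite{delzant}, and a
related bounded diameter lemma is due to Barnard \cite{barnard}.

As for Theorem B, exponential growth of orbits is familiar in free groups,
where Puder and Wu \cite{pw} found the rate for primitive elements. The
structure of $\Out(G)$ for one-ended $G$ is due to Sela \cite{sela},
Bowditch \cite{bow} and Levitt \cite{levitt}. Mirzakhani's theorem is an
input to both of our theorems, and we do not reprove it.

The paper is organised as follows. Section \ref{basics} states the results
that we quote. Theorem A is proved in Section \ref{surfaces}. Theorem B is
proved for one-ended groups in Section \ref{oneend}, and in general in
Section \ref{arbitrary}.

\medskip\noindent{\bf Notation.} We fix a point $o\in X$. An \emph{axis} of
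a nontrivial element of $G$ is a geodesic line of $X$ joining its fixed
points at infinity. Constants may depend on $G$, $X$ and the fixed data of
the section in which they appear. They never depend on the curve or the
automorphism being counted.

\section{Background}\label{basics}

We use freely the standard geometry of hyperbolic spaces: stability of
quasigeodesics, the local-to-global principle for quasigeodesics, and
nearest point projections \cite{cdp}. We write $\ML$ for the space of
measured laminations and $\mu$ for Thurston's measure on it.

\begin{theorem}\label{mirz}
Let $\Sigma$ be a compact orientable surface of genus $h$ with $b$ boundary
components, and suppose $d=6h-6+2b>0$. Let $\gamma$ be a nonzero positive
combination of essential non-peripheral closed curves, and let $\mathcal O$
be its orbit under the pure mapping class group. There is
$\mathfrak c(\gamma)>0$ with the following properties.
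\begin{enumerate}
\item If $\gamma$ is simple, then
$L^{-d}\sum_{\beta\in\mathcal O}\delta_{\beta/L}$ converges vaguely to
$\mathfrak c(\gamma)\mu$.
\item For any geometric action of $\pi_1(\Sigma)$ on a geodesic space, the
stable length $\ell$ extends continuously to $\ML$, and
\[
\#\{\beta\in\mathcal O:\ell(\beta)\le L\}\sim
\mathfrak c(\gamma)\,\mu\{\ell\le1\}\,L^d .
\]
\end{enumerate}
\end{theorem}

\begin{proof} See \cite{mir1} for (1), and \cite{mir2,eps,es} for (2).
\end{proof}

Part (2) applies to the restriction of $\ell$ to a quasiconvex subgroup of
$G$. Indeed, such a subgroup acts geometrically, with the same lengths, on
a large closed neighbourhood of its orbit with the path metric.

\begin{theorem}\label{finite}
The subgroups of $G$ isomorphic to $\pi_1(S)$ fall into finitely many
conjugacy classes.
\end{theorem}

\begin{proof} This was stated by Gromov; see \cite{rs1,delzant}.
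\end{proof}

\begin{theorem}\label{canon}
Fix a finite generating set of $G$, and let $F$ be the free group on it.
For every $q$ there is $\kappa$ with the following property. Given a
solution in $G$ of $q$ equations of the form $x_1x_2x_3=1$, one can
represent each variable $x$ by a reduced $(\kappa,\kappa)$-quasigeodesic
word $w(x)$, with $w(x^{-1})=w(x)^{-1}$, in such a way that for each
equation the word $w(x_1)w(x_2)w(x_3)$ is conjugate in $F$ to a word of
length at most $\kappa$.
\end{theorem}

\begin{proof}
Take canonical representatives \cite[Theorem 4.2]{rs2}. See
\cite[\S9]{dg} for this form, including the quasigeodesic property, which
survives free reduction.
\end{proof}

\begin{theorem}\label{generic}
Almost every $\lambda\in\ML(S)$ has the following properties. Its support
is maximal. Its pull-back to each finite cover is minimal, filling and
uniquely ergodic. No leaf lifts to a relatively compact subset of an
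infinite cover.
\end{theorem}

\begin{proof}
Laminations with non-maximal support lie in countably many cones of
positive codimension. Almost every $\lambda$ determines a recurrent
Teichm\"uller ray \cite{masur1}. Recurrence passes to finite covers and
implies the second property \cite{masur2}. For the third we follow Scott
and Swarup \cite{ss}. By Scott's theorem, a compact subset of an infinite
cover embeds in a proper essential subsurface of a finite cover. Such a
subsurface contains no leaf of a minimal filling lamination.
\end{proof}

We call these laminations \emph{generic}. If $\lambda_n\to\lambda$ and
$\lambda$ is generic, then the supports converge in the Hausdorff topology,
because any limit of them contains the maximal support of $\lambda$.

\begin{theorem}\label{jsj}
If $G$ is one-ended, it has a finite bipartite graph of groups
decomposition with infinite cyclic edge groups, whose Bass--Serre tree $T$
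is invariant under all automorphisms, such that the following hold.
\begin{enumerate}
\item The vertices of $T$ of one colour, called \emph{cyclic}, have
maximal cyclic stabilisers. Distinct cyclic vertices have distinct
stabilisers.
\item The other vertex groups are quasiconvex, and each is either
\emph{rigid} or \emph{hanging}. A hanging group is the fundamental group of
a compact hyperbolic surface whose boundary components correspond
bijectively to the incident edges.
\item Dehn twists in the edges, together with the homeomorphisms of hanging
surfaces that fix the boundary pointwise, generate a subgroup of finite
index in $\Out(G)$. The twists in the edges generate an abelian group whose
rank is the number of edges minus the number of cyclic vertices.
\end{enumerate}
\end{theorem}

\begin{proof} See \cite{sela,bow,gl} for the decomposition and
\cite{levitt} for (3). \end{proof}

We count a hanging pair of pants as rigid. A closed surface group consists
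of one hanging vertex.

\section{Surface subgroups}\label{surfaces}

Let $H=\pi_1(S)$ be a subgroup of $G$, and let $A\subset\Out(H)$ be the
image of its normaliser. Thus $A$ is a group of mapping classes, possibly
reversing orientation, and it preserves $\ell$. In this section a
\emph{curve} is an essential simple closed curve on $S$.

Fix a hyperbolic metric on $S$, and denote its lengths by $|\cdot|$. Fix an
$H$-equivariant coarsely Lipschitz map $f:\HH\to Ho$. Using an equivariant
partition of unity, choose a continuous $H$-invariant function
$\Delta(x,y)$ that differs from $d(f(x),f(y))$ by a bounded amount. A
geodesic lamination is \emph{$K$-straight} if
\[
\Delta(x,y)\ge |xy|/K-K
\]
whenever $x$ and $y$ lie on a lift of one leaf. So $f$ maps its leaves to
quasigeodesics, with constants depending only on $K$.

\begin{lemma}\label{straight}
There is $K$ such that every $A$-orbit of curves contains a $K$-straight
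curve.
\end{lemma}

\begin{proof}
Let $\beta$ be a curve. Choose a one-vertex triangulation of $S$ having
$\beta$ as an edge. It has $q=4g-2$ triangles. Conjugate the inclusion
$H\to G$ so that the image of $\beta$ has least word length in its
conjugacy class, and apply Theorem \ref{canon} to the edges. Powers of a
shortest word in a nontrivial conjugacy class are uniform quasigeodesics.
Hence so is the bi-infinite word $w(\beta)^\infty$.

Remove an open disc, which we call a \emph{hole}, from each triangle. Map
the rest of $S$ to the rose with fundamental group $F$, so that each edge
$x$ spells $w(x)$ and the boundary of each hole spells a word of length at
most $\kappa$. Theorem \ref{canon} says that this is possible. Make the map
transverse to the midpoints of the petals. Their preimage consists of
disjoint arcs and circles, co-oriented and labelled by generators. The arcs
end on the holes, so there are at most $q\kappa$ of them. A path avoiding
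the holes now \emph{reads} a word. The value of this word in $G$ depends
only on the homotopy class of the path in $S$, and loops read a conjugate
of the inclusion $H\to G$.

A loop parallel to one of the circles reads the empty word. Since $H$
injects, each circle therefore bounds a disc in $S$. Erase the outermost
circles together with everything inside them, holes included. Call the
remaining labelled arcs and holes the \emph{pattern} $P$. Every loop can be
pushed off the erased discs, so $P$ still reads a conjugate of the
inclusion. A path across an erased disc used to read a word trivial in $G$.
So the word which a lift of $\beta$ reads in $P$ comes from
$w(\beta)^\infty$ by deleting subwords trivial in $G$. It is a
quasigeodesic with the same constants.

The pattern has a bounded number of arcs and holes. Hence, as $\beta$
varies, only finitely many patterns occur up to homeomorphism of $S$.
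Choose representatives $P_1,\dots,P_n$ among those that occur, and let $a$
be a homeomorphism taking $P$ to some $P_i$. Both patterns read conjugates
of the inclusion, so $a\in A$. The curve $a\beta$ reads a uniform
quasigeodesic in $P_i$.

Let $D_i$ be the graph dual to the lift of $P_i$ to $\HH$. Its vertices are
the complementary regions, and its edges are the arcs. It is connected and
$D_i/H$ is finite. Reading gives an equivariant simplicial map from $D_i$
to the Cayley graph of $G$. In particular $H$ acts freely on $D_i$, which
is therefore equivariantly quasi-isometric to $\HH$. A lift of $a\beta$
traces a path in $D_i$ whose image in $G$ is a uniform quasigeodesic. The
map is $1$-Lipschitz, so the path is a uniform quasigeodesic in $D_i$ as
well. It thus stays uniformly close to the corresponding geodesic of $\HH$,
and $f$ maps that geodesic to a uniform quasigeodesic. There are finitely
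many $D_i$, so one $K$ serves for all $\beta$.
\end{proof}

\begin{lemma}\label{proper}
For any $C$ and $K'$ there is a finite set $A_0\subset A$ with the
following property. If an axis in $X$ of the curve $\beta$ comes within $C$
of $Ho$, and $a\beta$ is $K'$-straight for some $a\in A$, then $a\in A_0$.
\end{lemma}

\begin{proof}
Let $a$ be induced by $t\in G$. The axes of $t\beta t^{-1}$ lie in a
bounded neighbourhood of $Ho$, by straightness. One of them comes within
$C$ of $tHo=Hto$. So the coset $Ht$ contains an element moving $o$ a
bounded distance. There are finitely many such cosets.
\end{proof}

From now on $K$ is the constant of Lemma \ref{straight}. The next lemma
will make the constant in \eqref{main} positive.

\begin{lemma}\label{maximal}
Some maximal geodesic lamination is $K$-straight and is a Hausdorff limit
of curves.
\end{lemma}

\begin{proof}
Take a pants decomposition, and a curve $\beta_0$ which joins each two of
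the three cuffs in every pair of pants. Let $\beta_n$ be obtained from
$\beta_0$ by $n$ left twists about every cuff. The $\beta_n$ converge to a
maximal lamination $\Lambda$, made of the cuffs and three spiralling leaves
in each pair of pants.

In $H$ we have $\beta_n=z_1^n\cdots z_k^n\beta_0$. Here the $z_i$ generate
the stabilisers of the successive lifts of cuffs crossed by one period of a
lift of $\beta_0$, and $z_{k+1}=\beta_0z_1\beta_0^{-1}$. The elements $z_i$
and $z_{i+1}$ have no common power, so they have no common fixed point in
$\partial X$. By the local-to-global principle, for large $n$ the periodic
path from $o$ spelled by this product is a uniform quasigeodesic. So the
axes of $\beta_n$ pass within a bounded distance of $o$.

Choose $a_n\in A$ with $a_n\beta_n$ $K$-straight. By Lemma \ref{proper} we
have $a_n=a$ along a subsequence. Then $a\beta_n\to a\Lambda$, and
$a\Lambda$ is $K$-straight because $\Delta$ is continuous.
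\end{proof}

Two curves may be conjugate in $G$ without lying in one $A$-orbit. We show
that this is rare. Conjugacy of curves is understood up to inversion.

\begin{lemma}\label{rare}
Let $H_2\subset G$ be a copy of $\pi_1(S)$, possibly equal to $H$, with its
own notion of straightness. Fix $K'$. Almost every $\lambda\in\ML$ has a
conical neighbourhood with the following property. If a $K'$-straight curve
$\beta$ of $H$ in this neighbourhood is conjugate in $G$ to a $K'$-straight
curve $\beta'$ of $H_2$, then some element conjugating $\beta$ to $\beta'$
conjugates $H$ to $H_2$.
\end{lemma}

\begin{proof}
Let $\lambda$ be generic, and suppose that $(\beta_n,\beta_n')$ are
counterexamples with $\beta_n\to\lambda$ projectively. Write
$\beta_n'=t_n\beta_nt_n^{-1}$. The element $t_n$ carries the quasigeodesic
of $\beta_n$, which lies in $Ho$, to within a bounded distance of that of
$\beta_n'$, which lies in $H_2o$. After conjugating in $H$ and in $H_2$, we
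may therefore assume that $d(o,t_no)$ is bounded, and then that $t_n=t$.
Put $H'=t^{-1}H_2t$ and $H_0=H\cap H'$. Then $H'\ne H$ and
$\beta_n\in H_0$.

The elements $h\in H$ for which $tho$ is within a given distance of $H_2o$
form finitely many cosets $H_0h$. So the closed geodesics $\hat\beta_n$
determined by $\beta_n$ on $\hat S=\HH/H_0$ stay in a fixed compact set.
They accumulate on a lift of a leaf of $\lambda$. By Theorem \ref{generic},
$\hat S$ is closed. Hence the inclusions of $H_0$ in $H$ and $H'$ give two
finite coverings $p,p':\hat S\to S$.

The curves $\hat\beta_n$ converge projectively to $p^*\lambda$, by unique
ergodicity. Pass to a subsequence with $\beta_n'\to\lambda'$ projectively.
Since $\hat\beta_n$ is a component of $p'^{-1}(\beta_n')$, we get
$i(p^*\lambda,p'^*\lambda')=0$, and so these two laminations are
proportional. Thus $\lambda$ belongs to
\[
Z_t=\{\lambda:\ p^*\lambda\in p'^*\ML\}.
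\]
Pull-back is piecewise linear, so $Z_t$ is a finite union of polyhedral
cones. There are countably many $t$. It remains to show that $Z_t$ has
empty interior.

Suppose not, and take a filling pair of curves $\alpha_1,\alpha_2$ in its
interior. The group $J=\langle H,H'\rangle$ commensurates $H_0$, so it acts
on the circle $\partial H_0$. The action is faithful, since an element
acting trivially centralises a non-elementary subgroup of $G$. For each
curve in $Z_t$, the family of its lifts is invariant under both $H$ and
$H'$. So $J$ acts faithfully on the square tiling of the plane dual to the
lifts of $\alpha_1\cup\alpha_2$. The stabiliser of a square has order at
most $8$, and $H$ has finitely many orbits of squares. Hence $H$ has finite
index in $J$.

Being torsion-free, $J$ is the fundamental group of a closed surface $S_J$
covered by $S$. Every curve in an open subset of $\ML(S)$ is pulled back
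from $S_J$. Comparing dimensions gives $3|\chi(S)|\le3|\chi(S_J)|$, so
$J=H$. Then $H'$ is a subgroup of $H$ of finite index and of the same
genus. So $H'=H$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
We first replace straightness by a condition whose boundary has measure
zero. For $R>0$ and $0\neq\lambda\in\ML$ put
\[
m(\lambda)=\min\bigl(\Delta(x,y)-|xy|/K\bigr),
\]
where $x,y$ run over the pairs on a lifted leaf of $\lambda$ with
$|xy|\le R$. By the local-to-global principle we can fix $R$ and $K'$ so
that $m(\lambda)\ge-2K$ implies that $\lambda$ is $K'$-straight. The
function $m$ is invariant under scaling, and continuous at generic points.
Choose $k\in(K,2K)$ such that $\{m=-k\}$ is null, and put
\[
\U=\{\lambda:\ m(\lambda)\ge-k\}.
\]
The boundary of the cone $\U$ is null. By Lemma \ref{straight}, $\U$ meets
every $A$-orbit of curves.

Moreover $\U$ has interior points. Take a train track closely approximating
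the lamination of Lemma \ref{maximal}. It is maximal, and it is recurrent
because it fully carries a curve. So it carries an open subset of $\ML$.
If the approximation is close enough, every leaf segment of length $R$ of a
carried lamination is close to a $K$-straight one, and $m>-k$ on this open
set.

Next we extend the length. Let $\beta\in\U$ be a curve, and let $x(s)$ be a
lift of it parametrised by arc length. Then $f(x(s))$ is a uniform
quasigeodesic. If $y(s)\in\R$ is the coordinate of its projection to an
axis, then
\[
\Delta\bigl(x(s),x(s+\tau)\bigr)=y(s+\tau)-y(s)+O(1)
\qquad(\tau>0).
\]
Averaging over $s$ gives
\begin{equation}\label{length}
\ell(\beta)=F_\tau(\beta)+O(|\beta|/\tau),\qquad
F_\tau(\beta)=\frac1\tau\int_0^{|\beta|}
\Delta\bigl(x(s),x(s+\tau)\bigr)\,ds .
\end{equation}
Each $F_\tau$ is the integral of a continuous function on the unit tangent
bundle, so it extends to a continuous homogeneous function on $\ML$. By
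\eqref{length}, as $\tau\to\infty$ these functions converge locally
uniformly on the closure of the set of weighted curves in $\U$. This
closure contains the interior of $\U$. So $\ell$ extends continuously to
it, and satisfies $\ell(\lambda)\ge|\lambda|/K'$ there.

Now we count. Give each curve $\beta\in\U$ of type $\gamma$ the weight
$1/n(\beta)$, where $n(\beta)$ is the number of curves of type $\gamma$ in
$\U$ that are conjugate to $\beta$ in $G$. This number is finite, since all
these curves have hyperbolic length at most $K'\ell(\beta)$. The number we
want is the total weight of the curves with $\ell\le L$.

By Lemma \ref{proper} there is a finite set $A_0$, containing the identity,
such that $A\beta\cap\U=A_0\beta\cap\U$ for every curve $\beta\in\U$. Put
\[
n_0(\lambda)=\#(A_0\lambda\cap\U).
\]
Mapping classes are piecewise linear and $\partial\U$ is null, so $n_0$ is
locally constant off a closed null cone. By Lemma \ref{rare} with $H_2=H$,
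we have $n=n_0$ on the curves outside another closed null cone. By Theorem
\ref{mirz}(1), such cones contain $o(L^{6g-6})$ curves of hyperbolic length
at most $K'L$, and each has weight at most $1$.

The function equal to $1/n_0$ on $\U\cap\{\ell\le1\}$, and to $0$
elsewhere, is bounded, has compact support, and is continuous almost
everywhere. So Theorem \ref{mirz}(1) shows that the total weight is
asymptotic to $\mathfrak c(\gamma)B(H,X)L^{6g-6}$, where
\[
B(H,X)=\int_{\U\cap\{\ell\le1\}}\frac{d\mu}{n_0}.
\]
This is finite, and it is positive because $\U$ has interior points.

To obtain \eqref{main}, sum over the finitely many types of curves and,
by Theorem \ref{finite}, the finitely many conjugacy classes of subgroups
$H$. By Lemma \ref{rare}, only $o(L^{6g-6})$ classes are counted more than
once.
\end{proof}

\section{Groups with one end}\label{oneend}

In this section $G$ is one-ended, and $\gamma$ may be any finite list of
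nontrivial conjugacy classes. Its length is the sum of their lengths.

Let $E$ be the set of edges of the graph in Theorem \ref{jsj}. For each
cyclic vertex $u$ choose a generator $z_u$. The group of an edge $e$ at $u$
is generated by a power $z_u^{m_e}$. We realise $G$ by a graph of spaces,
with a circle for each cyclic vertex, a finite complex for each rigid
vertex, the surface $\Sigma_v$ for each hanging vertex $v$, and an annulus
for each edge. The group
\[
M=\Z^E\times\prod_v\Mod(\Sigma_v,\partial\Sigma_v)
\]
acts on this space, with $\Z^E$ acting by twists in the annuli. Its image
has finite index in $\Out(G)$.

We say that $\gamma$ \emph{meets} $\Sigma_v$ if one of its entries is a
non-peripheral class of $\pi_1(\Sigma_v)$, or translates along a line of
$T$ through a lift of $v$. An entry that translates along a line of $T$
passes through finitely many cyclic vertices in each period. Each such
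passage is a \emph{turn}, and determines a pair $(e,e')$ of edges of $E$
at one cyclic vertex. Define a seminorm on $\R^E$ by
\[
\|x\|=\sum_{\text{turns }(e,e')}|x_e-x_{e'}|.
\]
It is a direct sum of seminorms, one for each cyclic vertex $u$. Let $r_u$
be the codimension of the kernel of the summand at $u$, and let
$r=\sum r_u$. When the $\Sigma_v$ are orientable, of genus $g_v$ with $b_v$
boundary components, put
\begin{equation}\label{exponent}
d=r+\sum_{\gamma\text{ meets }\Sigma_v}(6g_v-6+2b_v).
\end{equation}

\begin{theorem}\label{oneended}
The function $\num(L,\gamma)$ is bounded by a polynomial. If the hanging
surfaces are orientable, then $\num(L,\gamma)\sim cL^d$ for some $c>0$.
\end{theorem}

The proof rests on a formula for length with bounded additive error. For a
cyclic vertex $u$ of $T$, let $Y_u\subset X$ be an axis of its stabiliser,
oriented by the chosen generator. These lines have two properties.
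\begin{itemize}
\item[(a)] If $w\ne u$, the projection of $Y_w$ to $Y_u$ has bounded
diameter. Otherwise the two stabilisers would share a power.
\item[(b)] If $u$ lies between $w$ and $w'$ in $T$, every geodesic from
$Y_w$ to $Y_{w'}$ passes within a bounded distance of $Y_u$. This is
because the line of $u$ separates the universal cover of the graph of
spaces, which is quasi-isometric to $X$.
\end{itemize}
Write $\tau_u(w,w')$ for the signed distance along $Y_u$ from the
projection of $Y_w$ to that of $Y_{w'}$. By (a) it is defined up to $O(1)$.

\begin{lemma}\label{distance}
Let $h\in G$ translate along a line of $T$ with successive cyclic vertices
$u_i$, where $hu_i=u_{i+n}$. Then
\[
\ell(h)=\sum_{i=1}^n\Bigl(d(Y_{u_i},Y_{u_{i+1}})+
|\tau_{u_i}(u_{i-1},u_{i+1})|\Bigr)+O(n).
\]
\end{lemma}

\begin{proof}
Write $Y_i=Y_{u_i}$. Let $y_i,x_i\in Y_i$ be projections of points of
$Y_{i-1}$ and $Y_{i+1}$ respectively. Then
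$d(x_{i-1},y_i)=d(Y_{i-1},Y_i)+O(1)$.

Let $j>i$. The projection of $x_j$ to $Y_i$ is within $O(1)$ of $x_i$. For
$j=i+1$ this is (a). For larger $j$, the geodesic from $x_j$ to its
projection passes near $Y_{i+1}$ by (b), and (a) applies again. Also by
(b), the geodesic from $x_{i-1}$ to $x_j$ passes near $Y_i$. Therefore
\[
d(x_{i-1},x_j)=d(x_{i-1},y_i)+d(y_i,x_i)+d(x_i,x_j)+O(1).
\]
Iterate this with $j=kn$, divide by $k$, and let $k\to\infty$. Since
$x_{kn}$ is within $O(1)$ of $h^kx_0$, the lemma follows.
\end{proof}

Let $W$ be the diagonal matrix on $\R^E$ whose entry at an edge $e$ at $u$
is $m_e\ell(z_u)$.

\begin{lemma}\label{formula}
There are positive combinations $\gamma_v$ of closed curves on the
$\Sigma_v$, and a function $\theta:M\to\R^E$, such that for all
$\varphi\in M$ and $t\in\Z^E$,
\begin{align}
\ell(\varphi\gamma)&=\sum_v\ell(\varphi\gamma_v)+\|\theta(\varphi)\|+O(1),
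\label{sum}\\
\theta(t\varphi)&=\theta(\varphi)+Wt+O(1).\label{shift}
\end{align}
The $\gamma_v$ do not depend on $X$. We have $\gamma_v\ne0$ exactly when
$\gamma$ meets $\Sigma_v$. If $\Sigma_v$ is orientable, the curves of
$\gamma_v$ are essential and non-peripheral.
\end{lemma}

\begin{proof}
An entry of $\gamma$ in a cyclic or rigid vertex group is fixed by $M$. A
non-peripheral entry in $\pi_1(\Sigma_v)$ is put into $\gamma_v$ with
weight $1$. To the remaining entries we apply Lemma \ref{distance}. A lift
of $\varphi$ acts on $T$, taking the line of an entry to the line of its
image. So we must follow the two kinds of term as $\varphi$ varies.

\emph{Distances.} If the vertex between $u_i$ and $u_{i+1}$ is rigid, the
distance term stays bounded. If it is a lift of a hanging vertex $v$, let
$b$ and $b'$ generate the two edge groups. Then
\begin{equation}\label{arc}
\ell(bb')=2\,d(Y_{u_i},Y_{u_{i+1}})+O(1).
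\end{equation}
This is clear when the distance is bounded. When it is large, let
$\sigma$ be a shortest segment between the two lines. Each of $b$ and $b'$
moves a point $x$ by twice its distance from the relevant line, up to
$O(1)$. So the translates $\sigma,b\sigma,bb'\sigma,\dots$ fit together
with bounded gaps and bounded backtracking, which gives \eqref{arc}. The
error depends only on the conjugacy classes of $b$ and $b'$, and $M$ fixes
these. We put $bb'$ into $\gamma_v$ with weight $1/2$.

The two edges determine an essential arc of $\Sigma_v$. If $\Sigma_v$ is
orientable, then, as it is not a pair of pants, some simple closed curve
crosses this arc essentially. Twisting about it makes the arc arbitrarily
long. By \eqref{arc}, $bb'$ is then neither trivial nor peripheral.

\emph{Turns.} For each cyclic vertex choose a lift $u$ to $T$. Let
$\varphi_u$ be the lift of $\varphi$ that fixes the line of $u$ pointwise
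in the universal cover. It commutes with $z_u$ and fixes each edge at $u$.
For each $e\in E$ at this vertex, choose a cyclic vertex $w_e$ at distance
two from $u$ across a lift of $e$, and put
\[
\theta_e(\varphi)=\tau_u(w_e,\varphi_uw_e).
\]
The twist $t$ acts by $z_u^{m_et_e}$ on the vertex space across this edge.
This gives \eqref{shift}.

Let $w$ be any fixed cyclic vertex at distance two from $u$ across a lift
of $e$. We claim that
\begin{equation}\label{same}
\tau_u(w,\varphi_uw)=\theta_e(\varphi)+O(1).
\end{equation}
Translating by a power of $z_u$, we may assume that $w$ and $w_e$ are
adjacent to the same vertex. If that vertex is rigid, $\varphi_u$ moves
both by the same power of $z_u$, and \eqref{same} follows. If it is
hanging, consider the universal cover of the surface. Its boundary lines,
other than the one facing $u$, are linearly ordered, and $\varphi_u$
preserves the order. For some $k$, the vertex $w$ lies between
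$z_u^{-km_e}w_e$ and $z_u^{km_e}w_e$. Hence $\varphi_uw$ lies between the
same translates of $\varphi_uw_e$. In a hyperbolic metric on the surface,
projection to a boundary line is monotone for this order. The surface group
is quasiconvex, so projection to $Y_u$ is monotone up to a bounded error.
This proves \eqref{same}.

By \eqref{same}, the term of a turn $(e,e')$ becomes
$|\theta_e(\varphi)-\theta_{e'}(\varphi)|+O(1)$. Adding all the terms gives
\eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oneended}]
The orbit $\Out(G)\gamma$ is a finite union of $M$-orbits. They all have
the same value of \eqref{exponent}, because automorphisms preserve $T$. So
it suffices to count $M\gamma$.

Let $\Omega$ be the $M$-orbit of the tuple $(\gamma,(\gamma_v)_v)$. By
\eqref{sum}, the projection $\Omega\to M\gamma$ has finite fibres, and by
equivariance they all have the same size. We therefore count $\Omega$,
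using its other projection
\[
\Omega\longrightarrow\prod_vM\gamma_v .
\]
Each fibre of this map is a union of $\Z^E$-orbits.

The kernel $V$ of the seminorm $t\mapsto\|Wt\|$ is defined by the equations
$m_et_e=m_{e'}t_{e'}$, one for each turn. It is a rational subspace of
codimension $r$. By \eqref{sum} and \eqref{shift}, the stabiliser of
$\gamma$ in $\Z^E$ lies in $V$. It has finite index in $V\cap\Z^E$, because
the orbit of $\gamma$ under that group has bounded length. Since $\Z^E$ is
central in $M$, every point of $\Omega$ has this same stabiliser in $\Z^E$.
Moreover, by \eqref{shift}, each $\Z^E$-orbit has a point where
$\|\theta\|=O(1)$. So a fibre contains finitely many $\Z^E$-orbits, and by
equivariance their number is the same for all fibres.

Consider the fibre over $(\gamma_v')_v$, and put
$R=L-\sum\ell(\gamma_v')$. By \eqref{sum} and \eqref{shift}, counting its
points of length at most $L$ amounts to counting lattice points in a fixed
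number of balls of radius $R+O(1)$ in the normed space $\R^E/V$. The centres
of the balls vary, but that does not affect the main term. So the count is
zero when $R$ is below a fixed constant, it is $O((1+|R|)^r)$ in general,
and as $R\to\infty$ it is asymptotic to
\[
c_0\prod_u\ell(z_u)^{-r_u}\,R^r,
\]
uniformly over the fibres. Here $c_0>0$ does not depend on $X$.

If $\Sigma_v$ is orientable and $\gamma_v\ne0$, Theorem \ref{mirz}(2) shows
that the counting function of $M\gamma_v$ is asymptotic to
$\mathfrak c(\gamma_v)B_vL^{d_v}$. Here $d_v=6g_v-6+2b_v$, and $B_v$ is the
Thurston measure of $\{\ell\le1\}$ in $\ML(\Sigma_v)$. Summing over the
$\gamma_v'$ by parts, one surface at a time, we find that the number of
points of $\Omega$ of length at most $L$ is asymptotic to
\begin{equation}\label{constant}
\frac{c_0\,r!}{d!}\,\prod_u\ell(z_u)^{-r_u}
\prod_{\gamma_v\ne0}\bigl(d_v!\,\mathfrak c(\gamma_v)B_v\bigr)\cdot L^d .
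\end{equation}

If $\Sigma_v$ is not orientable, the preimages of the elements of
$M\gamma_v$ in the orientable double cover lie in one mapping class group
orbit. So their counting function is bounded by a polynomial, and the same
summation bounds $\num(L,\gamma)$ by a polynomial.
\end{proof}

\begin{corollary}
Suppose that the hanging surfaces are orientable and that $\gamma$ has
finite stabiliser in $\Out(G)$. Then
\[
\num(L,\gamma)\sim c(\gamma)\prod_vB_v\prod_u\ell(z_u)^{1-\deg u}\cdot L^D,
\]
where $D=\sum_v(6g_v-6+2b_v)+\sum_u(\deg u-1)$ and $c(\gamma)>0$ does not
depend on $X$. In particular, the relative frequency of two such orbits is
the same for every geometric action of $G$.
\end{corollary}

\begin{proof}
If $\gamma$ missed $\Sigma_v$, the mapping classes of $\Sigma_v$ would fix
it. Also $r$ must equal the rank $\sum_u(\deg u-1)$ of the group of twists.
Since $r_u\le\deg u-1$, equality holds for each $u$. Now apply
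\eqref{constant} to each $M$-orbit in $\Out(G)\gamma$.
\end{proof}

\section{Arbitrary hyperbolic groups}\label{arbitrary}

\begin{proof}[Proof of Theorem B]
Write $G=G_1*\cdots*G_k$, with each factor one-ended or infinite cyclic.

Suppose first that $\gamma$ lies in a one-ended factor. An automorphism
takes that factor to a conjugate of an isomorphic $G_i$, and every
isomorphism between two factors extends to an automorphism of $G$. So
$\Out(G)\gamma$ is a disjoint union of finitely many orbits, one in each
isomorphic factor. Free factors are quasiconvex, and Theorem
\ref{oneended} applies to each of these orbits with the same exponent.

Now suppose that $\gamma$ lies in no one-ended factor. If it lies in a
cyclic factor $\langle s\rangle$, apply an automorphism $s\mapsto sh$ with
$h\ne1$ in another factor. We may thus assume that the cyclic normal form
of $\gamma$ involves at least two factors. Since $G$ is not free of rank
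two, we can group the factors as $G=P*Q$, with $P$ non-elementary, so that
\[
\gamma=p_1q_1\cdots p_nq_n,\qquad n\ge1,
\]
is cyclically reduced. For $h\in P$, conjugate $P$ by $h$ and fix $Q$. This
takes $\gamma$ to the cyclically reduced word
\[
(hp_1h^{-1})q_1\cdots(hp_nh^{-1})q_n .
\]
Its conjugacy class determines $hp_1h^{-1}$ up to $n$ choices, and its
length is $O(R)$ when $h$ has word length at most $R$. There are
exponentially many such $h$. The centraliser of $p_1$ is cyclic and
undistorted, so only $O(R)$ of them give any one conjugate of $p_1$. Hence
$\num(L,\gamma)$ grows at least exponentially. It grows at most
exponentially because $G$ does.
\end{proof}

The free group of rank two is covered by Theorem \ref{mirz}, since all its
automorphisms are induced by homeomorphisms of the one-holed torus.

\section{Conclusions and questions}

Lemma \ref{straight} shows that if $H$ has finite index in its normaliser,
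then all simple geodesics of $S$ are uniform quasigeodesics in $X$, whether
or not $H$ is quasiconvex. For representations in $PSL_2(\mathbb C)$,
Bowditch \cite{bow2} and Minsky \cite{minsky} asked whether conditions of
this kind force a representation to be quasi-Fuchsian. For the punctured
torus this has recently been settled \cite{torus}. Our argument depends on
discreteness and does not answer the question in higher genus.

We have not obtained asymptotics when the surfaces are non-orientable.
There Theorem \ref{mirz} is false as stated, as Gendulphe \cite{gendulphe}
showed. Lemma \ref{formula} does not need orientability, so for Theorem B
the only missing ingredient is the count on a single non-orientable
surface.

Finally, we have no error term. The cone $\U$ and the extension of $\ell$
were both obtained by soft arguments. It would be interesting to know
whether the power saving of \cite{emm} survives distortion, and how the
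constant in \eqref{main} grows with $g$ in a fixed hyperbolic $3$-manifold.

\end{document}
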